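\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage[british]{babel}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\E{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\F{\mathbb{F}}
\newcommand\cN{\mathcal{N}}
\newcommand\cS{\mathcal{S}}
\newcommand\x{\mathbf{x}}
\newcommand\eps{\varepsilon}
\newcommand\ord{\operatorname{ord}}
\newcommand{\kron}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\Mod}[1]{\;(\mathrm{mod}\,#1)}

\begin{document}
\title[The tuples conjecture for almost all binary forms]{The tuples
conjecture for almost all positive definite binary quadratic forms}
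\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $h_1,\dots,h_t$ be distinct integers. A positive definite binary
quadratic form is expected to represent all of $n+h_1,\dots,n+h_t$ for
infinitely many $n$, unless a congruence prevents this. We prove the
conjecture, for arbitrary $t$ and arbitrary shifts, for all primitive forms
whose discriminant avoids a set of density zero. For each such form the
number of these $n\leq N$ exceeds $N/(\log N)^{O_t(1)}$ for arbitrarily
large $N$.

The proof constructs tuples of almost primes whose large prime factors are
as independent, with respect to a given group of quadratic characters, as
reciprocity allows.

As an application we determine, for almost all forms, the longest run of
consecutive integers that is represented infinitely often.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The prime tuples conjecture has a counterpart for the integers represented
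by a positive definite binary quadratic form $f$. If no congruence stands
in the way, there should be infinitely many $n$ for which $f$ represents
each of $n+h_1,\dots,n+h_t$. In terms of the representation function
$R_f(n)=|\{(x,y)\in\Z^2: f(x,y)=n\}|$, this says that
\begin{equation}\label{correlation}
\sum_{n\leq N}R_f(n+h_1)\cdots R_f(n+h_t)
\end{equation}
is unbounded. Quantitative versions have been formulated by Freiberg,
Kurlberg and Rosenzweig \cite{fkr} for sums of two squares, and by Heimrath
\cite{heimrath} for general forms.

Hooley \cite{hooley} answered a question of Littlewood by settling the case
$t=3$ for sums of two squares. Br\"udern and Dietmann \cite{bd} treated
pairs for general forms, and triples for the discriminants $-4$ and $8$.
For $t\geq4$, Freiberg's recent account \cite{freiberg} of sums of two
squares records only special patterns, which come from algebraic
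identities. The Maynard--Tao sieve finds many represented numbers within a
long pattern, but does not specify their positions; see \cite{mcgrath}.
The recent advances on shifted convolutions, such as \cite{walsh}, concern
two shifts.

Much more is known when the shifts move with a second variable. Matthiesen
\cite{matthiesen} evaluated $\sum_n\prod_iR_{f_i}(\psi_i(n))$
asymptotically for every system of affine-linear forms
$\psi_i:\Z^d\to\Z$ of finite complexity. She singled out
\eqref{correlation}, which has infinite complexity, as the case of greatest
interest, and noted that it is inaccessible to the nilpotent
Hardy--Littlewood method. In this paper we show that \eqref{correlation} is
unbounded, and infinitely often within a power of $\log N$ of its expected
size, for every pattern and almost every form without a local obstruction.

\subsection*{Notation}
We put $[N]=\{1,\dots,N\}$. The $p$-adic valuation is $\ord_p$, and
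$\nu(n)$ is the number of distinct primes dividing $n$. Probability and
expectation are denoted by $\PP$ and $\E$. Binary quadratic forms over $\Z$
are always primitive and positive definite. Their discriminants need not be
fundamental.

A \emph{system} is a tuple $\Psi=(\psi_1,\dots,\psi_t)$ of polynomials
$\psi_i(n)=a_in+b_i\in\Z[n]$ with $a_i>0$, such that the numbers $b_i/a_i$
are distinct. We write $\|\Psi\|=\max_i\max(a_i,|b_i|)$. The system is
\emph{admissible} if no prime divides all values of $\psi_1\cdots\psi_t$.

\subsection*{Results}
Let $\mathbf f=(f_1,\dots,f_t)$ be a tuple of forms. We call
$(\mathbf f,\Psi)$ \emph{locally soluble} if the equations
\begin{equation}\label{equations}
f_i(x_i,y_i)=\psi_i(n),\qquad i\in[t],
\end{equation}
have a common solution in $\Z_p$ for every prime $p$. Let
$$\cN_{\mathbf f,\Psi}(N)
=|\{n\in[N]: R_{f_1}(\psi_1(n))\cdots R_{f_t}(\psi_t(n))>0\}|.$$

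\begin{theorem}\label{main}
For every $t\geq2$ there is a constant $C=C(t)$ such that the following
holds. Let $\Delta\geq16$ and $H\geq2$. Then all but
$$O_t\bigg(\Delta\,\frac{(\log H)(\log\log\Delta)^{C}}{\log\Delta}\bigg)$$
of the discriminants $D\in[-\Delta,-1]$ have the following property.
Whenever $f_1,\dots,f_t$ are forms of discriminant $D$, and $\Psi$ is a
system with $\|\Psi\|\leq H$ for which $(\mathbf f,\Psi)$ is locally
soluble, there are arbitrarily large $N$ with
$$\cN_{\mathbf f,\Psi}(N)\geq\frac{N}{(\log N)^{C}}.$$
\end{theorem}

The theorem covers all classes of forms of a non-exceptional discriminant,
and all patterns of size up to $H$, simultaneously. Eliminating $n$ from
\eqref{equations} turns it into an integral Hasse principle, with
infinitely many solutions, for $t-1$ quadratic equations in $2t$ variables.

Here the form stays fixed while $N$ tends to infinity. This distinguishes
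Theorem \ref{main} from results obtained by averaging over coefficients,
such as the work of Skorobogatov and Sofos \cite{ss} on Schinzel's
hypothesis. In those the variable is bounded in terms of the coefficients,
so each member of the family receives only finitely many solutions.

We shall deduce Theorem \ref{main} from a statement in which only
boundedly many characters compete.

\begin{theorem}\label{coset}
For every $t\geq2$ there is a constant $C_0=C_0(t)$ such that the following
holds. Let $\Psi$ be an admissible system of $t$ polynomials. Let $V$ be a
group of real characters modulo $Q$ with $|V|\geq C_0$, and let $\chi_0$ be
any real character modulo $Q$. Suppose that there is an integer $n_0$ with
$\chi(\psi_i(n_0))=1$ for all $i\in[t]$ and all $\chi$ in the coset
$\chi_0V$. Then for every sufficiently large $N$ there is $\chi\in\chi_0V$
such that
$$|\{n\in[N]:\chi(p)=1\text{ for all primes }
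p\mid\psi_1(n)\cdots\psi_t(n)\}|\geq\frac{N}{(\log N)^{C_0}}.$$
\end{theorem}

These results fall short of the full conjecture in two respects. They give
no asymptotic formula for \eqref{correlation}. They also do not decide the
conjecture for any form named in advance: the exceptional set in Theorem
\ref{main} could contain $-4$, and even every prime discriminant.

For our application, let $\ell(f)$ be the largest $t$ such that, for every
$p$, the form $f$ represents $t$ consecutive $p$-adic integers over $\Z_p$.
No run of consecutive integers represented by $f$ is longer than $\ell(f)$.

\begin{theorem}\label{runs}
For all negative discriminants $D$ outside a set of density zero, every
form $f$ of discriminant $D$ represents infinitely many runs of $\ell(f)$
consecutive integers.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{runs} from Theorem \ref{main}]
If $p$ is odd and $\kron Dp=-1$, then no value of $f$ has $p$-adic
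valuation $1$, and hence $\ell(f)<2p$. The discriminants for which there is
no such $p\leq P$ have relative density $\prod_{2<p\leq P}\frac{p+1}{2p}$.
For the others, apply Theorem \ref{main} to the systems $(n+1,\dots,n+t)$
with $2\leq t<2P$; the case $\ell(f)=1$ is trivial. Now let $P\to\infty$.
\end{proof}

\subsection*{Methods}
The sieve provides many $n$ for which $\psi_1(n)\cdots\psi_t(n)$ has a
bounded number of prime factors. Finding $\chi\in\chi_0V$ that equals $1$
at all of them means solving a bounded number of inhomogeneous linear
equations over $\F_2$. The combination of almost primes with a bounded list
of candidates goes back to the work of Gupta and Murty \cite{gm} and
Heath-Brown \cite{hb-artin} on primitive roots. Our difficulty is that the
equations may be inconsistent, because a product of divisors of the
$\psi_i(n)$ might lie in the common kernel of $V$. The sieve shows that this
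is rare when at most two of the $\psi_i(n)$ are involved. With three or
more, the product can be far larger than the range of $n$.

We therefore sieve a much longer system, which contains many overlapping
copies of $\Psi$. These copies are the edges of a hypergraph. For $t=2$
this device is due to Heath-Brown \cite{hb-divisor}; see also \cite{ggpy}.
For general $t$ we use configurations of the kind that arise in the
arithmetic Kakeya problem \cite{kt}, whose link with the Chinese remainder
theorem is explained by Green and Ruzsa \cite{gr}. They are constructed in
Section \ref{configurations} and sieved in Section \ref{sieve}.

In Section \ref{descent} we show that the edges cannot all carry a
relation. A descent through sub-configurations, in the spirit of the
sampling argument of Katz and Trevisan \cite{katz-trevisan} for locally
decodable codes, confines most relations to boundedly many divisors at each
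vertex. The relations that remain lead, by Szemer\'edi's theorem, to
polynomial sequences in characteristic $2$. Such sequences are periodic,
and this contradicts what the sieve says about pairs of vertices.

The passage from Theorem \ref{coset} to Theorem \ref{main} occupies Sections
\ref{forms} and \ref{reduction}. It follows Erd\H os's method \cite{erdos}
for finding multiplicative boxes in sets of integers.

\section{Results on representation by binary quadratic forms}\label{forms}

We collect the local and global facts needed for the reduction.

\begin{lemma}\label{local}
Let $f$ be a form of discriminant $D$ and let $p$ be a prime.
\begin{enumerate}
\item[(a)] If $p\nmid2D$, then $f$ represents every unit over $\Z_p$. If in
addition $\kron Dp=1$, then $f$ represents every element of $\Z_p$.
\item[(b)] If $p\mid D$ is odd, then there is a sign $\eps_p(f)$ such that
$f$ represents over $\Z_p$ every unit $u$ with $\kron up=\eps_p(f)$.
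\item[(c)] For any $D_0\neq0$, the forms with discriminant in $D_0\Z_p^*$
fall into at most $16$ classes under $\mathrm{GL}_2(\Z_p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A non-degenerate binary form over $\F_p$ takes every non-zero value, so
Hensel's lemma gives the first part of (a). If $\kron Dp=1$, then $f$ is
equivalent to $xy$ over $\Z_p$, which gives the second.

By primitivity, one of $f(1,0)$, $f(0,1)$ and $f(1,1)$ is a unit $u$. So
$f$ represents all of $u\Z_p^{*2}$, which proves (b). It also follows that
$f$ is equivalent to $u(x^2+bxy+cy^2)$ for some $b,c\in\Z_p$. Substitutions
$x\mapsto x+ky$ and $y\mapsto u'y$ show that the class of the second factor
is determined by its discriminant modulo $\Z_p^{*2}$. Since
$[\Z_p^*:\Z_p^{*2}]\leq4$, we obtain (c).
\end{proof}

\begin{lemma}\label{global}
Let $f$ be a form of discriminant $D$.
\begin{enumerate}
\item[(a)] Let $S$ be a finite set of primes containing those that divide
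$2D$. Suppose that $m\geq1$ is represented by $f$ over $\Z_p$ for all
$p\in S$, and let $m'$ be the largest divisor of $m$ with no prime factor
in $S$. Then $\kron D{m'}=1$.
\item[(b)] For every $R\geq1$ there is $w\geq1$, coprime to $R$, with the
following property. If $m\geq1$ is represented by $f$ over every $\Z_p$,
then $w^2m$ is represented by $f$ over $\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $f=ax^2+bxy+cy^2$. Since $4af=(2ax+by)^2-Dy^2$, the Hilbert
symbol $(am,D)_p$ equals $1$ for $p\in S$ and at infinity. For $p\notin S$
the form represents $1$ over $\Z_p$. Hence $(a,D)_p=1$ and
$(am,D)_p=\kron Dp^{\ord_pm}$. Now apply the product formula.

(b) We use two classical theorems \cite[Ch.~9, \S1]{cassels}. First, a
positive integer that is everywhere locally represented by $f$ is
represented by some form in the genus of $f$. Second, two forms in the same
genus are related by a rational substitution whose denominator is coprime
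to any prescribed integer. Let $w$ be the product of such denominators over
the finitely many classes in the genus.
\end{proof}

\begin{lemma}\label{weil}
Let $\Psi$ be a system of $t$ polynomials, and let $q>2\|\Psi\|^2$ be a
prime that is sufficiently large in terms of $t$. For any signs
$\eps_1,\dots,\eps_t$ there is an integer $n$ with
$\kron{\psi_i(n)}q=\eps_i$ for all $i$.
\end{lemma}

\begin{proof}
Modulo $q$ the $\psi_i$ are non-constant and have distinct roots. By Weil's
bound for character sums, there are $2^{-t}q+O_t(\sqrt q)$ such residues
$n$.
\end{proof}

Lemmas \ref{local} and \ref{weil} show that $(\mathbf f,\Psi)$ is locally
soluble whenever $D$ is a square unit in $\Z_p$ for all $p$ up to a bound
depending on $\Psi$. So for each $\Psi$ the hypothesis of Theorem
\ref{main} holds for a positive proportion of discriminants.

\section{A reduction of the main theorem to cosets of characters}
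\label{reduction}

In this section we deduce Theorem \ref{main} from Theorem \ref{coset}. Fix
$r\geq1$ with $2^r\geq C_0$, and put $C=\max(C_0,r)+1$. Call
$(\mathbf f,\Psi)$ \emph{exceptional} if it is locally soluble and
$\cN_{\mathbf f,\Psi}(N)<N/(\log N)^C$ for all large $N$. We first show that
exceptional pairs cannot fill a box.

\begin{proposition}\label{no-box}
Let $\Psi$ be a system, let $D_0<0$ be an integer, and let $S$ be the set of
primes dividing $t!\,D_0a_1\cdots a_t$. Let $q_{j,0},q_{j,1}$, for
$j\in[r]$, be $2r$ distinct primes outside $S$ to which Lemma \ref{weil}
applies. For each $\omega\in\{0,1\}^r$ let $\mathbf f^\omega$ be a tuple of
forms of discriminant
$$D_\omega=D_0\,q_{1,\omega_1}\cdots q_{r,\omega_r}.$$
Suppose that the following data do not depend on $\omega$:
\begin{enumerate}
\item the class of $f_i^\omega$ over $\Z_p$, for $i\in[t]$ and $p\in S$;
\item the sign $\eps_{ij}=\eps_{q_{j,\omega_j}}(f_i^\omega)$, for $i\in[t]$
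and $j\in[r]$.
\end{enumerate}
Then the pairs $(\mathbf f^\omega,\Psi)$ are not all exceptional.
\end{proposition}

\begin{proof}
We may assume that all the pairs are locally soluble. Choose pairwise
coprime $w_1,\dots,w_t$ such that $w_i$ has the property in Lemma
\ref{global}(b) for every $f_i^\omega$. We take them coprime to the primes
in $S$, to the $q_{j,\beta}$, and to all $a_ib_l-a_lb_i$ with $i\neq l$.
Let $S'$ consist of $S$, the $q_{j,\beta}$ and the primes dividing
$w_1\cdots w_t$. We claim that for each $p\in S'$ there is $n_p\in\Z_p$
such that
\begin{equation}\label{np}
\psi_i(n_p)/w_i^2\in f_i^\omega(\Z_p^2)\setminus\{0\}
\qquad\text{for all $i$ and $\omega$}.
\end{equation}

For $p\in S$, take a local solution. By (1) it serves for all $\omega$. At
most one value $\psi_i(n_p)$ vanishes. If one does, replace $n_p$ by
$n_p+a_ip^{2k}u$, where $u$ is a non-zero value of $f_i^\omega$ and $k$ is
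large. Then $\psi_i(n_p)$ becomes $(a_ip^k)^2u$, while the other values
change by squares of units.

For $p=q_{j,\beta}$, choose $n_p$ with $\kron{\psi_i(n_p)}p=\eps_{ij}$ for
all $i$. Then \eqref{np} follows from Lemma \ref{local}(b) if
$\omega_j=\beta$, and from Lemma \ref{local}(a) otherwise.

For $p\mid w_l$, choose $n_p$ with $\psi_l(n_p)=w_l^2$. All the numbers in
\eqref{np} are then units, and Lemma \ref{local}(a) applies. This proves
the claim.

Both \eqref{np} and the valuations of the $\psi_i(n_p)$ persist on a
neighbourhood of $n_p$. Put $c_i=\prod_{p\in S'}p^{\ord_p\psi_i(n_p)}$.
Choose a progression $n_1+R\Z$ inside all these neighbourhoods, where $R$ is
composed of primes in $S'$ and divisible by each $c_i$, and where $n_1>0$ is
so large that each $\psi_i(n_1)$ is positive. The polynomials
$$\varphi_i(n)=\psi_i(n_1+Rn)/c_i$$
form a system whose values have no prime factor in $S'$. Every other prime
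exceeds $t$ and divides no leading coefficient, so this system is
admissible.

Let $Q=4|D_0|\prod_{p\in S'}p$, and let $\chi_\omega$ be the character
modulo $Q$ induced by $\kron{D_\omega}{\cdot}$. These characters form a
coset of the group of order $2^r$ generated by the symbols
$\kron{q_{j,0}q_{j,1}}{\cdot}$. Lemma \ref{global}(a), applied to
$m=\psi_i(n_1)/w_i^2$, gives $\chi_\omega(\varphi_i(0))=1$.

By Theorem \ref{coset}, for each large $N$ there are $\omega$ and at least
$N/(\log N)^{C_0}$ integers $n\in[N]$ such that $\kron{D_\omega}p=1$ for
all $p\mid\varphi_1(n)\cdots\varphi_t(n)$. For such $n$, the integer
$\psi_i(n_1+Rn)/w_i^2$ is represented by $f_i^\omega$ over every $\Z_p$, by
\eqref{np} for $p\in S'$ and by Lemma \ref{local}(a) for $p\notin S'$.
Hence $f_i^\omega$ represents $\psi_i(n_1+Rn)$ over $\Z$, and
$$\cN_{\mathbf f^\omega,\Psi}(n_1+RN)\geq N/(\log N)^{C_0}.$$
Some $\omega$ occurs for infinitely many $N$. Since $C>C_0$, the
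corresponding pair is not exceptional.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{coset}]
Implied constants in this proof depend only on $t$. For each discriminant
that fails the conclusion, fix one exceptional pair $(\mathbf f,\Psi)$ with
$\|\Psi\|\leq H$. Put $Y=(H\log\Delta)^B$, where $B=B(t)$ is large.

At most $O(\Delta/Y)$ discriminants are divisible by the square of a prime
$p>Y$. To count those with fewer than $r$ prime factors above $Y$, we use
the bound
$$\sum_{n\leq\Delta}g(n)\ll\frac{\Delta}{\log\Delta}
\exp\Big(\sum_{p\leq\Delta}\frac{g(p)}p\Big),$$
which holds for multiplicative $g$ with $0\leq g\leq1$; see \cite{hr}. Take
$g(p^k)=1$ for $p\leq Y$ and $g(p^k)=1/\log\log\Delta$ for $p>Y$. This
shows that there are $O(\Delta(\log Y)(\log\log\Delta)^r/\log\Delta)$ such
discriminants. Both contributions are acceptable.

Write each remaining discriminant as $D=D_0q_1\cdots q_r$, with primes
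$Y<q_1<\dots<q_r$ not dividing $D_0$. Sort these discriminants according to
$\Psi$, to $D_0$, to the intervals $I_j=(2^{s_j},2^{s_j+1}]\cap\Z$ that
contain the $q_j$, and to the data (1) and (2) of Proposition \ref{no-box}.
By Lemma \ref{local}(c), the number of classes with a given $D_0$ is
$O((H\log\Delta)^{O(1)}16^{t\nu(D_0)})$, with an exponent independent of
$B$.

Regard a non-empty class as a subset of $I_1\times\dots\times I_r$, of
density $\delta$ say. By Proposition \ref{no-box} it contains no product of
$r$ sets of size two; the $2r$ primes in such a product would be distinct
because of the ordering of the $q_j$. Choose two independent uniform
elements from each $I_j$. By $r$ applications of the Cauchy--Schwarz
inequality, all $2^r$ resulting points lie in the class with probability at
least $\delta^{2^r}$. Therefore
$$\delta^{2^r}\leq\sum_j|I_j|^{-1}\leq2r/Y.$$
Since $\prod_j|I_j|\leq\Delta/|D_0|$, the number of remaining discriminants
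is
$$\ll\Delta\,Y^{-2^{-r}}(H\log\Delta)^{O(1)}
\sum_{d\leq\Delta}\frac{16^{t\nu(d)}}{d}
\ll\Delta\,Y^{-2^{-r}}(H\log\Delta)^{O(1)}.$$
This is $O(\Delta/\log\Delta)$ when $B$ is large enough.
\end{proof}

\section{Configurations of dilated patterns}\label{configurations}

The rest of the paper is devoted to Theorem \ref{coset}. Fix $t\geq2$ and
distinct rationals $h_1,\dots,h_t$. For a rational vector space $W$, define
$\pi_i:W\times W\to W$ by $\pi_i(u,j)=u+h_ij$.

\begin{definition}
A \emph{configuration} is a finite non-empty set $E\subseteq W\times W$
whose elements have distinct second coordinates. Its elements are called
\emph{edges}. The \emph{vertex of type $i$} of an edge $e$ is
$v_i(e)=(i,\pi_i(e))$.
\end{definition}

The product of configurations over $W$ and $W'$ is a configuration over
$W\oplus W'$, and $\pi_i(e,e')=(\pi_i(e),\pi_i(e'))$.

The basic example is the \emph{grid} $G_M$. Let $W$ have a basis $s_{l,x}$
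indexed by $l\in[t]$ and $x\in[M]$. To $\x\in[M]^t$ attach the edge
$$e(\x)=\sum_{l\in[t]}(-h_ls_{l,x_l},\,s_{l,x_l}),
\qquad\text{so that}\qquad
\pi_i(e(\x))=\sum_{l\neq i}(h_i-h_l)s_{l,x_l}.$$
We may thus identify the edges of $G_M$ with the points of $[M]^t$, and its
vertices of type $i$ with the elements of $[M]^{[t]\setminus\{i\}}$. The
map $v_i$ forgets the $i$th coordinate.

\subsection*{Realisation by linear polynomials}
Every configuration can be realised in such a way that each edge becomes a
copy of $\Psi$, up to factors that no character modulo $Q$ detects.

\begin{lemma}\label{realisation}
Let $\Psi$ be an admissible system with $b_i/a_i=h_i$, and let $Q$ and $n_0$
be such that all $\psi_i(n_0)$ are coprime to $Q$. Let $E$ be a
configuration. Then there is an admissible system $(L_v)$, indexed by the
vertices of $E$, and for each edge $e$ a linear polynomial $n_e\in\Z[n]$
with positive leading coefficient, such that
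$$\psi_i(n_e(n))=c_{e,i}\,L_{v_i(e)}(n)\qquad\text{and}\qquad
L_{v_i(e)}(n)\equiv\psi_i(n_0)\Mod Q$$
for all $e$, $i$ and $n$. Each $c_{e,i}$ is a product of primes congruent to
$1$ modulo $Q$.
\end{lemma}

\begin{proof}
Apply a generic linear map $W\to\Q$, clear denominators and translate. This
does not change which edges share which vertices. We may therefore assume
that the edges are $e=(u_e,j_e)\in\Z^2$, with distinct $j_e\in[J]$.

Let $Q'$ be a multiple of $Qa_1\cdots a_t$ that exceeds every
$|a_ib_l-a_lb_i|$ and is divisible by all primes up to the number of
vertices. Since $\Psi$ is admissible, we may alter $n_0$ within its class
modulo $Q$ so that all $\psi_i(n_0)$ are coprime to $Q'$.

By the theorem of Green and Tao \cite[Thm 1.2]{gt}, any set of primes of
positive relative density contains arbitrarily long progressions. So there
are $y_0,y_1>0$ such that $y_0+jy_1$ is a prime congruent to $1$ modulo $Q'$
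for $0\leq j\leq J$. In particular $y_0\equiv1$ and $y_1\equiv0\Mod{Q'}$.
The primes $d_e=y_0+j_ey_1$ are distinct. Hence there is $x_0$ with
$x_0\equiv n_0\Mod{Q'}$ and $x_0\equiv-u_ey_1\Mod{d_e}$ for every $e$. Put
$$x(n)=x_0+nQ'\prod_{e}d_e,\qquad n_e(n)=\frac{x(n)+u_ey_1}{d_e}.$$
Then $n_e\in\Z[n]$, and
$$d_e\,\psi_i(n_e(n))=a_ix(n)+b_iy_0+(a_iu_e+b_ij_e)y_1.$$
Since $a_iu_e+b_ij_e=a_i\pi_i(e)$, the right-hand side depends only on the
vertex $v=v_i(e)$. Call it $P_v(n)$, and note that
$P_v(n)\equiv\psi_i(n_0)\Mod{Q'}$.

Let $g_v$ be the greatest common divisor of the coefficients of $P_v$. It
is coprime to $Q'$, so it divides $\prod_ed_e$. It is also divisible by
$d_e$ whenever $v=v_i(e)$. Thus $L_v=P_v/g_v$ and $c_{e,i}=g_v/d_e$ satisfy
the required relations.

It remains to check that $(L_v)$ is an admissible system. Distinct vertices
of the same type give polynomials $P_v$ with equal leading coefficients and
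different constant terms. If vertices of types $i\neq l$ gave proportional
polynomials, then $y_1$ would divide $(a_lb_i-a_ib_l)y_0$. So $Q'$ would
divide $a_lb_i-a_ib_l$, which is impossible. Finally, a prime dividing $Q'$
divides no value of any $L_v$. Any other prime exceeds the number of
vertices, and each $L_v$ has at most one root modulo it.
\end{proof}

\subsection*{Relations in characteristic two}
We next construct a configuration that supports few relations over $\F_2$.
We use the multidimensional Szemer\'edi theorem \cite{fk}: given $d$, $k$
and $\delta>0$, for large $P$ every subset of $[P]^d$ of density at least
$\delta$ contains a set $z+a\{0,\dots,k\}^d$ with $a\geq1$.

\begin{lemma}\label{rigid}
For every $\eta>0$ there is a configuration $F$, whose size depends only on
$t$ and $\eta$, with the following property. Let $g$ be a map from the
vertices of $F$ to a finite $\F_2$-vector space $\Gamma$ that takes no
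non-zero value twice. Then there are at most $\eta|F|$ edges $e$ for which
$g(v_1(e)),\dots,g(v_t(e))$ sum to zero without all being zero.
\end{lemma}

\begin{proof}
Put $\delta=\eta/2t$, and choose $P$ as above for $d=t-1$ and $k=2^t$. Let
$Z$ be the set of arrays $z=(z_{il})_{i\neq l}$ with entries in $[P]$. With
$\epsilon_1,\dots,\epsilon_t$ the standard basis of $\Q^t$, define
$$y(z)=\sum_{i\neq l}\frac{z_{il}}{h_i-h_l}\,(-h_l\epsilon_i,\,\epsilon_i)
\in\Q^t\times\Q^t.$$
Let $M_0$ be large, and consider the points $e(\x,z)=(e(\x),y(z))$ for
$\x\in[M_0]^t$ and $z\in Z$. They need not form a configuration, but we
define their vertices as before. There are at most $tM_0^{t-1}|Z|$ of these
vertices. Let $g$ be a map on them that takes no non-zero value twice. Say
that $(\x,z)$ is \emph{$i$-related} if
$$\sum_{l\in[t]}g(v_l(e(\x,z)))=0\qquad\text{and}\qquad
g(v_i(e(\x,z)))\neq0.$$

\begin{claim}\label{dense}
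For each $i$, the proportion of $i$-related pairs is less than $\delta$.
\end{claim}

Suppose not. Then we can fix $\x$ and all $z_{i'l}$ with $i'\neq i$ so that
a proportion at least $\delta$ of the rows
$(z_{il})_{l\neq i}\in[P]^{t-1}$ are $i$-related. These rows include a set
$z^0+a\{0,\dots,2^t\}^{t-1}$. For $l\neq i$ the vertex of type $l$ does not
depend on $z_{il}$, while the vertex of type $i$ is an injective function
of $\sum_{l\neq i}z_{il}$. Let $G(s)$ be the value of $g$ at the vertex of
type $i$ for which this sum is $\sum_{l\neq i}z^0_{l}+as$.

Let $0\leq s<2^t$, and add up the relations at the points of
$z^0+a((s,0,\dots,0)+\{0,1\}^{t-1})$. The terms of type $l\neq i$ cancel in
pairs. Writing $T$ for the shift $s\mapsto s+1$, we are left with
$(1+T)^{t-1}G(s)=0$. Now apply $(1+T)^{2^t-t+1}$ and evaluate at $0$. In
characteristic $2$ this gives
$$G(0)+G(2^t)=(1+T)^{2^t}G(0)=0.$$
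So $g$ takes the non-zero value $G(0)$ twice. This contradiction proves the
claim.

Now choose $z(\x)\in Z$ uniformly and independently for each $\x$, and let
$F=\{e(\x,z(\x)):\x\in[M_0]^t\}$. This is a configuration, because
$G_{M_0}$ is one. For a map $\phi$ from the vertices of all the $e(\x,z)$
to $\{-1,0,1\}$, Hoeffding's inequality shows that
\begin{equation}\label{sampling}
\Big|\E_{e\in F}\prod_l\phi(v_l(e))
-\E_{\x,z}\prod_l\phi(v_l(e(\x,z)))\Big|\leq\delta
\end{equation}
fails with probability at most $2\exp(-\delta^2M_0^t/2)$. There are at most
$3^{tM_0^{t-1}|Z|}$ maps $\phi$. If $M_0$ is large in terms of $t$ and
$\eta$, we may therefore fix $F$ so that \eqref{sampling} holds for all of
them.

Given $g$ as in the lemma, extend it by zero to the vertices that do not
belong to $F$. Fix $i$. For a linear map $\lambda:\Gamma\to\F_2$, put
$\phi(v)=0$ if $v$ has type $i$ and $g(v)=0$, and put
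$\phi(v)=(-1)^{\lambda(g(v))}$ otherwise. The average of
$\prod_l\phi(v_l(e))$ over $\lambda$ is the indicator function of being
$i$-related. By \eqref{sampling} and Claim \ref{dense}, at most $2\delta|F|$
edges of $F$ are $i$-related. Summing over $i$ completes the proof.
\end{proof}

\section{Sieve estimates}\label{sieve}

Throughout this section and the next, $\Gamma$ is a finite $\F_2$-vector
space and $\sigma:(\Z/Q\Z)^*\to\Gamma$ is a surjective homomorphism. The
following definition lists what we shall learn from the sieve. It depends on
two parameters $X$ and $\theta$.

\begin{definition}
A family $(N_v)$ of integers in $[1,X^2]$, coprime to $Q$ and with
$\sigma(N_v)=0$, is \emph{separated} if the following hold.
\begin{enumerate}
\item[(S1)] $\prod_vN_v$ is square-free and has no prime factor
$p\leq X^\theta$.
\item[(S2)] If $a\mid\prod_vN_v$ and $1<a\leq X^{1/2}$, then
$\sigma(a)\neq0$.
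\item[(S3)] If $v\neq v'$, $a\mid N_v$, $a'\mid N_{v'}$ and
$\sigma(a)=\sigma(a')$, then $a\in\{1,N_v\}$.
\end{enumerate}
\end{definition}

We need the fundamental lemma with explicit dependence on the dimension.

\begin{lemma}\label{fundamental}
There is an absolute constant $A\geq1$ such that the following holds. Let
$K\geq2$, and let $z$ be large in terms of $K$. For each prime $p\leq z$,
remove $\rho(p)\leq\min(K,p-1)$ residue classes modulo $p$ from an interval
of length $Y\geq z^{AK}$. Then the number of remaining integers lies between
$\frac34Y\Pi(z)$ and $\frac54Y\Pi(z)$, where
$\Pi(z)=\prod_{p\leq z}(1-\rho(p)/p)$.
\end{lemma}

\begin{proof}
The quantity $(1-\rho(p)/p)^{-1}$ is at most $p$ for $p<2K$, and at most
$(1-1/p)^{-2K}$ for $p\geq2K$. Hence
$$\prod_{w\leq p<w'}\Big(1-\frac{\rho(p)}p\Big)^{-1}
\leq K_0\Big(\frac{\log w'}{\log w}\Big)^{\kappa}\qquad(2\leq w<w'),$$
with $\kappa=2K$ and $K_0=e^{O(K)}$. Under this condition the upper and
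lower beta-sieves of level $z^s$, with $s\geq9\kappa+1$, have main terms
whose relative error is at most $e^{9\kappa-s}K_0^{10}$; see
\cite[Ch.~6]{fi}. Take the level to be $Y^{1/2}$, so that $s\geq AK/2$. The
remainder is at most $\sum_{d\leq Y^{1/2}}K^{\nu(d)}=O_K(Y^{2/3})$. This is
negligible, since $\Pi(z)\gg_K(\log z)^{-K}$.
\end{proof}

\begin{proposition}\label{sieve-prop}
Let $K\geq2$ and $\theta=1/(2AK)$, and suppose that $|\Gamma|$ is
sufficiently large in terms of $K$ alone. Let $(L_v)$ be an admissible
system of at most $K$ polynomials, all of whose values are coprime to $Q$
and lie in the kernel of $\sigma$. Let $\cS$ be the set of integers
$n\in(X,2X]$ for which $\prod_vL_v(n)$ has no prime factor
$p\leq X^\theta$. If $X$ is large in terms of all these data, then
$|\cS|\gg_KX/(\log X)^K$, and a uniformly random $n\in\cS$ has the
following properties.
\begin{enumerate}
\item[(a)] $\PP(p\mid L_v(n))\leq2/p$ for all $v$ and all primes
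$p\leq X^{1/2}$.
\item[(b)] The family $(L_v(n))$ is separated with probability at least
$3/4$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $z=X^\theta$, and call an integer \emph{rough} if it has no prime factor
$p\leq z$. Let $\rho(p)$ be the number of roots of $\prod_vL_v$ modulo $p$.
Lemma \ref{fundamental} gives $|\cS|\geq\frac34X\Pi(z)$. We may assume that
$z$ exceeds the absolute values of all leading coefficients and pairwise
resultants of the $L_v$. Then for $n\in\cS$ the values $L_v(n)$ are
pairwise coprime, and for rough $a$ the condition $a\mid L_v(n)$ selects one
class modulo $a$.

Restricting $n$ to a class modulo a rough number does not change $\rho(p)$
for $p\leq z$. Since $X/p\geq z^{AK}$ for $p\leq X^{1/2}$, Lemma
\ref{fundamental} proves (a). For larger moduli we sieve only up to $z^\eta$,
where $\eta\in(0,1/2]$ is fixed. Since
$\Pi(z^\eta)\leq2\eta^{-K}\Pi(z)$ for large $X$, we find that
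\begin{equation}\label{classes}
\PP(n\equiv b\Mod a)\leq4\eta^{-K}/a
\qquad\text{for all $b$ and all rough }a\leq X^{1-\eta}.
\end{equation}
We shall also use the standard bound $O(y/\log z)$ for the number of rough
integers up to $y\geq z$. To prove (b), we discard three sets of $n$.

First, discard those $n$ for which some $L_v(n)$ is not square-free. Their
number is $O(X/z+X^{1/2})=o(|\cS|)$, where the implied constant may depend
on the system.

Second, discard those $n$ for which some $L_v(n)$ has a divisor in the
interval $(X^{(1-\eta)/2},X^{(1+\eta)/2}]$. Such a divisor is rough and at
most $X^{3/4}$. The sum of $1/a$ over the rough $a$ in this interval is
$O(\eta/\theta)+o(1)$. By \eqref{classes}, with $1/4$ in place of $\eta$,
the discarded set has probability $O_K(\eta)$. We fix $\eta=\eta(K)$ so that
this is at most $1/10$.

Third, discard those $n$ for which $\prod_vL_v(n)$ has a square-free divisor
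$a$ with $1<a\leq X^{1-\eta}$ and $\sigma(a)=0$. Such an $a$ is rough and
has at most $1/\theta$ prime factors, so it confines $n$ to at most
$K^{1/\theta}$ classes modulo $a$. Writing $a=bp$ and using
\eqref{classes}, we see that the probability of this set is
$$\ll_K\sum_{\substack{b\leq X\\ b\text{ rough}}}\frac1b
\sum_{\substack{z<p\leq X\\ \sigma(p)=\sigma(b)}}\frac1p.$$
By Mertens's theorem for progressions modulo $Q$, the inner sum is
$|\Gamma|^{-1}\log(1/\theta)+o(1)$. The sum of $1/b$ is $O_K(1)$. So the
probability is $O_K(1/|\Gamma|)$ for large $X$, and we may assume that this
is at most $1/10$.

The remaining $n$ have probability at least $3/4$, and for them the numbers
$N_v=L_v(n)$ satisfy (S1) and (S2). Let $a$ and $a'$ be as in (S3). Since
$\sigma(N_v/a)=\sigma(a)$, we may assume that
$a\leq N_v^{1/2}\leq X^{(1+\eta)/2}$, and likewise for $a'$. The second step
then gives $a,a'\leq X^{(1-\eta)/2}$. Thus $aa'\leq X^{1-\eta}$ and
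$\sigma(aa')=0$, and the third step forces $aa'=1$.
\end{proof}

\section{The existence of an independent edge}\label{descent}

Let $(N_v)$ be a separated family indexed by the vertices of a
configuration. For each vertex define the subspace
$$U_v=\{\sigma(a):a\mid N_v\}\subseteq\Gamma.$$
By (S3) we have $U_v\cap U_{v'}=\{0\}$ for $v\neq v'$. Call an edge $e$
\emph{independent} if the sum $U_{v_1(e)}+\dots+U_{v_t(e)}$ is direct. The
next proposition is the core of the paper. It passes from the independence
of pairs of subspaces to the independence of $t$ of them.

\begin{proposition}\label{independent}
There is $K=K(t)$ such that, for any distinct rationals $h_1,\dots,h_t$,
some configuration $E$ with at most $K$ vertices has the following
property. Let $\theta=1/(2AK)$ and let $X$ be large. Let $(N_v)$ be a random
separated family, indexed by the vertices of $E$, such that
\begin{equation}\label{marginal}
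\PP(p\mid N_v)\leq4/p\qquad\text{for all $v$ and all primes }p\leq X^{1/2}.
\end{equation}
Then with positive probability some edge is independent.
\end{proposition}

\begin{proof}
\emph{Choice of parameters.} Fix an integer $m_0\geq4t^2$ such that
\begin{equation}\label{m0}
8t\log m+t+10\leq\sqrt m\qquad\text{for all }m\geq m_0.
\end{equation}
Let $F$ be the configuration of Lemma \ref{rigid} for $\eta=2^{-tm_0-2}$.
Put
$$M=m_0^{2^J},\qquad E=F\times G_M,\qquad K=t|F|M^{t-1},$$
where $J$ is so large that
\begin{equation}\label{top}
4\log(2AK)+1\leq\sqrt M.
\end{equation}
Then $E$ has at most $K$ vertices, and $K$ depends only on $t$.

For fixed $\tau\in(0,1/2]$ and large $X$, Mertens's estimates and
\eqref{marginal} give
\begin{equation}\label{mertens}
\E\sum_{\substack{p\mid N_v\\ p>X^\tau}}1\leq4\log\frac1\tau+1,
\qquad
\E\sum_{\substack{p\mid N_v\\ p\leq X^\tau}}\log p\leq5\tau\log X.
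\end{equation}
For the first bound we used that $N_v$ has at most three prime factors above
$X^{1/2}$.

Suppose for a contradiction that almost surely no edge is independent. For
each edge $e$ choose, as a function of $(N_v)$, vectors
$r_i(e)\in U_{v_i(e)}$ that are not all zero and satisfy
\begin{equation}\label{relation}
r_1(e)+\dots+r_t(e)=0.
\end{equation}
We shall show that the vectors attached to one vertex by different edges
span a small space.

\smallskip
\emph{Bundles.} A \emph{bundle} of type $i$ and size $m$ is a random
sequence $(\phi_s,\xi_s)_{s\in[m]}$, independent of $(N_v)$, in which each
term is uniformly distributed on $F\times[M]$ and
$v_i(\phi_1)=\dots=v_i(\phi_m)$. The terms may depend on each other in any
way. For $\x\in[M]^{[t]\setminus\{i\}}$, let $e_s(\x)$ be the edge of $E$
whose component in $F$ is $\phi_s$, and whose component in the grid has
$i$th coordinate $\xi_s$ and remaining coordinates $\x$. The edges
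$e_1(\x),\dots,e_m(\x)$ share their vertex of type $i$, which we call
$v(\x)$. Distinct $\x$ give distinct vertices. Put
$$S(\x)=\langle r_i(e_s(\x)):s\in[m]\rangle\subseteq U_{v(\x)}.$$
The \emph{rank} of the bundle is $\E\dim S(\x)$, where $\x$ is uniform and
independent of everything else.

\begin{claim}\label{rank}
Let $m=m_0^{2^j}$ with $0\leq j\leq J$. Every bundle of size $m$ has rank at
most $\sqrt m$.
\end{claim}

We use downward induction on $j$. For $j=J$, note that
$\dim U_v\leq\nu(N_v)$. The claim then follows from (S1), from
\eqref{mertens} with $\tau=\theta$, and from \eqref{top}.

Now let $j<J$, so that $m^2\leq M$, and suppose that bundles of size $m^2$
and any type have rank at most $m$. Take a bundle of type $i$ and size $m$.
For each $l\neq i$ let $B_l$ be a uniformly random sequence of $m^2$
distinct elements of $[M]$. These sequences are chosen independently of each
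other, of the bundle and of $(N_v)$. Let $B=\prod_{l\neq i}B_l$, so that
$|B|=m^{2(t-1)}$. The rank of the bundle equals
$$\E\,\frac1{|B|}\sum_{\x\in B}\dim S(\x).$$
By \eqref{relation}, each $S(\x)$ with $\x\in B$ is contained in
$$T=\langle r_l(e_s(\x)):l\neq i,\ s\in[m],\ \x\in B\rangle.$$

To bound $\dim T$, group the generators by fixing $l$, $s$ and the position
of $x_k$ in $B_k$ for every $k\notin\{i,l\}$. There are
$(t-1)\cdot m\cdot m^{2(t-2)}$ groups. Within a group only $x_l$ varies, and
the pairs $(\phi_s,x_l)$, for $x_l\in B_l$, form a bundle of type $l$ and
size $m^2$. The remaining grid coordinates, namely $\xi_s$ and the $x_k$,
are jointly uniform and independent of this new bundle. By the induction
hypothesis each group spans a space of expected dimension at most $m$.
Hence
\begin{equation}\label{dimT}
\E\dim T\leq(t-1)|B|.
\end{equation}

Put $\tau=m^{-2t}$. Let $a(\x)$ be the product of the primes $p\leq X^\tau$
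that divide $N_{v(\x)}$, and let $U^\flat(\x)$ be spanned by the $\sigma(p)$
with $p\mid a(\x)$. By \eqref{mertens} and Markov's inequality, the event
\begin{equation}\label{short}
\prod_{\x\in B}a(\x)\leq X^{1/2}
\end{equation}
fails with probability at most $10\tau|B|=10/m^2$. When it fails we use the
trivial bound $\dim S(\x)\leq m$. When it holds, (S1) and (S2) show that the
sum of the spaces $U^\flat(\x)$, for $\x\in B$, is direct. Therefore
$$\sum_{\x\in B}\dim\big(S(\x)\cap U^\flat(\x)\big)\leq\dim T.$$
Moreover, the codimension of $S(\x)\cap U^\flat(\x)$ in $S(\x)$ is at most
the number of primes $p>X^\tau$ dividing $N_{v(\x)}$. By \eqref{mertens} and
\eqref{dimT}, the rank of the bundle is therefore at most
$$\frac{10}{m}+(t-1)+(8t\log m+1).$$
In view of \eqref{m0}, this proves the claim.

\smallskip
\emph{Reduction to bounded dimension.} For each vertex $v$, of type $i$ say,
choose $m_0-1$ edges through $v$ uniformly at random. All these choices are
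independent of each other and of $(N_v)$. Let $U'_v\subseteq U_v$ be spanned
by the vectors $r_i(e')$ of the chosen edges $e'$. Thus
$|U_v'|\leq2^{m_0}$.

Let $e$ be a further independent uniform edge of $E$, and fix $i$. Given
$v=v_i(e)$, the edge $e$ and the edges chosen at $v$ are $m_0$ independent
uniform edges through $v$. They have the form $e_1(\x),\dots,e_{m_0}(\x)$
for a bundle of type $i$ and an independent uniform $\x$. In any list of
vectors, the number of terms outside the span of the others is at most the
dimension of the whole span. By symmetry and Claim \ref{rank},
$$\PP\big(r_i(e)\notin U'_{v_i(e)}\big)\leq\frac{\sqrt{m_0}}{m_0}
\leq\frac1{2t}.$$
We may therefore fix $(N_v)$ and the spaces $U_v'$ so that at least half of
the edges satisfy $r_i(e)\in U'_{v_i(e)}$ for all $i$. We may then fix a
point of the grid so that the same is true within the corresponding copy of
$F$.

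List the elements of each $U'_v$ as $g_1(v),\dots,g_{2^{m_0}}(v)$, allowing
repetitions. By the pigeonhole principle there are indices $k_1,\dots,k_t$
such that at least $2^{-tm_0-1}|F|$ edges of this copy of $F$ satisfy
$r_i(e)=g_{k_i}(v_i(e))$ for all $i$. Put $g(v)=g_{k_i}(v)$ when $v$ has
type $i$. Since $g(v)\in U_v$ and the spaces $U_v$ intersect trivially in
pairs, $g$ takes no non-zero value twice. Together with \eqref{relation},
this contradicts Lemma \ref{rigid}.
\end{proof}

\section{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{coset}]
Let $\Gamma$ be the dual group of $V$, written additively, and let
$\sigma(a)$ be the map $\chi\mapsto\chi(a)$. Since $V$ is a subgroup of the
dual of $(\Z/Q\Z)^*$, the homomorphism $\sigma$ is surjective.

Take $K$ and $E$ from Proposition \ref{independent}, with $h_i=b_i/a_i$.
Choose $C_0\geq K+1$ so large that Proposition \ref{sieve-prop} applies
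whenever $|\Gamma|\geq C_0$. This constant depends only on $t$. Let $(L_v)$
and $(n_e)$ be given by Lemma \ref{realisation}. The hypothesis on $n_0$
implies that
\begin{equation}\label{forced}
\sigma(L_v(n))=0\qquad\text{and}\qquad\chi_0(L_v(n))=1
\end{equation}
for all $v$ and $n$.

Let $X$ be large, and let $\cS$ be as in Proposition \ref{sieve-prop}. Let
$\cS'$ be the set of $n\in\cS$ for which $(L_v(n))$ is separated but has no
independent edge. If $|\cS'|\geq|\cS|/2$, then a uniformly random $n\in\cS'$
would satisfy \eqref{marginal}, contrary to Proposition \ref{independent}.
Hence for at least $|\cS|/4$ integers $n\in\cS$ the family $N_v=L_v(n)$ is
separated and has an independent edge $e$.

Fix such $n$ and $e$, and write $N_i=N_{v_i(e)}$. Suppose that
$a=a^{(1)}\cdots a^{(t)}$, where $a^{(i)}\mid N_i$, and that $\sigma(a)=0$.
Independence gives $\sigma(a^{(i)})=0$ for each $i$. By (S3) with $a'=1$,
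each $a^{(i)}$ is $1$ or $N_i$. So $\chi_0(a)=1$, by \eqref{forced}. It
follows that
$$\sigma(a)\longmapsto\chi_0(a),\qquad a\mid N_1\cdots N_t,$$
is a well-defined character of a subgroup of $\Gamma$. Extend it to
$\Gamma$. By duality there is then $\chi_1\in V$ with
$\chi_1(p)=\chi_0(p)$ for all $p\mid N_1\cdots N_t$. The character
$\chi=\chi_0\chi_1$ equals $1$ at all these primes. It also equals $1$ at
the prime factors of the $c_{e,i}$, which are congruent to $1$ modulo $Q$.
Thus
$$\chi(p)=1\qquad\text{for all }
p\mid\psi_1(n_e(n))\cdots\psi_t(n_e(n)).$$

There are only $|E||V|$ possible pairs $(e,\chi)$, so one of them occurs for
$\gg X/(\log X)^K$ values of $n$. These give distinct integers $n_e(n)$.
They lie in $[N]$ if we take $X=cN$, with $c>0$ small in terms of the
polynomials $n_e$. Since $C_0>K$, their number exceeds $N/(\log N)^{C_0}$
for large $N$. This proves Theorem \ref{coset}, and with it Theorems
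\ref{main} and \ref{runs}.
\end{proof}

\end{document}
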